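\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[top=3cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\X}{\mathsf X}
\newcommand{\B}{\mathsf B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Indistinguishability of heavy components]{Indistinguishability of heavy components in Boolean models on homogeneous spaces}
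\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Boolean models driven by invariant point processes on a homogeneous Riemannian manifold. We prove that heavy occupied components are indistinguishable under insertion tolerance, and heavy vacant components under deletion tolerance, with no moment or unimodularity assumption. On a symmetric space, heavy means of infinite volume. Unbounded components are indistinguishable if and only if they are all heavy. This recovers a theorem of Mu and Sapozhnikov and makes their uniqueness monotonicity for the vacant set unconditional. It can happen that not all unbounded vacant components are heavy: we give examples in Euclidean and hyperbolic spaces of every dimension $d\geq3$, with finite intensity when $d\geq21$. The proof also applies to graphs, where it answers a question of Lyons and Schramm on heavy clusters of insertion-tolerant percolation.
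\end{abstract}

\maketitle

\section{Introduction}

A \emph{Boolean model} is obtained by placing a ball around every point of a point process. The union of the balls is the \emph{occupied set} and the rest of the space is the \emph{vacant set}; see \cite{MR}. In hyperbolic space there can be infinitely many unbounded components \cite{Ty}, and one would like to know whether they all look alike. For insertion-tolerant percolation on unimodular transitive graphs, the indistinguishability theorem of Lyons and Schramm \cite{LS} says that they do. Mu and Sapozhnikov \cite[Theorem~1.1]{MS} carried this theorem over to Boolean models on symmetric spaces. For the vacant set they assume that
\begin{equation}\label{eq:MS}
\text{the vacant part of a unit ball has finitely many components in expectation,}
\end{equation}
which they verify in $\Hy^d$ under a $d$-th moment condition on the point process. We determine what happens without \eqref{eq:MS}, and we do so on all homogeneous spaces.

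\smallskip

Here is the setting. Let $\X$ be a connected non-compact Riemannian manifold of dimension $d\geq2$, with volume $\mu$, origin $0$ and closed balls $\B(x,r)$. Let $\Gamma$ be a closed group of isometries acting transitively on $\X$. For a locally finite point measure $\omega$, put
\[
\cO=\bigcup_{x\in\operatorname{supp}\omega}\B(x,1),\qquad \cV=\X\setminus\cO .
\]
Random radii are discussed in Section~\ref{sec:radii}. We use the notions of tolerance from \cite{HS}, as stated in the introduction of \cite{MS}. The law $\bP$ of $\omega$ is \emph{insertion-tolerant} if adding an independent uniform point of any bounded set of positive volume gives a law absolutely continuous with respect to $\bP$. It is \emph{deletion-tolerant} if the same holds for removing all points in any bounded set.

Let $\cS$ be $\cO$ or $\cV$. An \emph{invariant component property} is a measurable set $\cA$ of pairs $(x,\omega)$ that is preserved by the diagonal action of $\Gamma$ and by moving $x$ within its component of $\cS(\omega)$. Each component thus has \emph{type} $\cA$ or $\neg\cA$. The components in a given class are \emph{indistinguishable} if, for every such $\cA$, almost surely they all have the same type.

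Let $w:\Gamma\to(0,\infty)$ be the continuous homomorphism that turns the left Haar measure $dg$ into the right Haar measure $w(g)\,dg$. It equals $1$ on the compact stabilizer of $0$, so $w(g0)=w(g)$ defines a function on $\X$. A component $C$ is \emph{heavy} if $\int_Cw\,d\mu=\infty$, and \emph{light} otherwise. If $\Gamma$ is unimodular, as the full isometry group of a symmetric space is, then \emph{heavy means of infinite volume}.

\begin{theorem}[Indistinguishability]\label{thm:main}
Let $\bP$ be $\Gamma$-invariant. Assume that $\cS=\cO$ and $\bP$ is insertion-tolerant, or that $\cS=\cV$ and $\bP$ is deletion-tolerant.
\begin{itemize}
\item[(a)] The heavy components of $\cS$ are indistinguishable.
\item[(b)] The unbounded components of $\cS$ are indistinguishable if and only if almost surely they are all heavy.
\end{itemize}
\end{theorem}

The next proposition gives conditions under which unbounded components are heavy. Together with Theorem~\ref{thm:main}, its first case contains \cite[Theorem~1.1]{MS}. Its third case lowers the exponent $d$ of \cite[Proposition~1.2]{MS} to $\lfloor d/2\rfloor$, as far as indistinguishability is concerned.

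\begin{proposition}\label{prop:volume}
Let $\Gamma$ be unimodular and $\bP$ be $\Gamma$-invariant. Every unbounded occupied component has infinite volume. Almost surely so does every unbounded vacant component, in each of the following cases:
\begin{itemize}
\item[(a)] the expected number of unbounded vacant components meeting $\B(0,1)$ is finite;
\item[(b)] $\bE[\omega(\B(0,2))^{d-1}]<\infty$;
\item[(c)] $\X$ is $\R^d$ or $\Hy^d$ and $\bE[\omega(\B(0,2))^{\lfloor d/2\rfloor}]<\infty$;
\item[(d)] $\X$ is $\R^2$ or $\Hy^2$.
\end{itemize}
\end{proposition}

One might hope that \eqref{eq:MS} can simply be erased from the theorem of Mu and Sapozhnikov. This is false in every dimension above two.

\begin{theorem}\label{thm:example}
Let $\X$ be $\R^d$ or $\Hy^d$ with $d\geq3$. There is an isometry invariant law, both insertion- and deletion-tolerant, under which $\cV$ almost surely has infinitely many unbounded components of finite volume. In particular, its unbounded vacant components are not indistinguishable. If $d\geq2m+3$ for an integer $m\geq1$, one can arrange in addition that $\bE[\omega(\B(0,2))^p]<\infty$ for all $0<p<m/8$.
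\end{theorem}

Thus finite intensity is enough for $d=3$, but not for $d\geq21$. The moment exponent that is needed grows linearly in $d$; we do not determine its exact value.

\smallskip

In \cite[Theorem~1.3(b)]{MS}, uniqueness monotonicity for the vacant set is derived on symmetric spaces under \eqref{eq:MS}. We obtain it unconditionally.

\begin{theorem}[Uniqueness monotonicity]\label{thm:mono}
Let $0<\lambda_1<\lambda_2$. If the vacant set of the Poisson-Boolean model of intensity $\lambda_2$ almost surely has exactly one heavy component, then so does that of intensity $\lambda_1$. If $\X$ is a symmetric space, or more generally if $\Gamma$ is unimodular, then ``heavy'' may be replaced by ``unbounded''.
\end{theorem}

Our proof also gives a new result on graphs.

\begin{theorem}\label{thm:graph}
Let $G$ be a connected locally finite simple graph, $\Gamma$ a closed subgroup of $\operatorname{Aut}(G)$, and $O$ a non-empty finite set of vertices. Call a cluster $C$ heavy if $\sum_{x\in C\cap\Gamma O}|\Gamma_x|=\infty$, where $|\Gamma_x|$ is the Haar measure of the stabilizer of $x$. Then every $\Gamma$-invariant insertion-tolerant bond or site percolation on $G$ has indistinguishable heavy clusters.
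\end{theorem}

For transitive $\Gamma$, this answers \cite[Question~3.17]{LS}. Tang \cite{Tang} proved the statement for Bernoulli percolation and quasi-transitive $\Gamma$, and left the general case open; we know of no later solution. If $G$ is a Cayley graph, $\Gamma$ is a subgroup and $O$ consists of the identity, then Theorem~\ref{thm:graph} is the relative indistinguishability theorem anticipated by Hutchcroft and Pan \cite[Section~1.1]{HP}.

\smallskip

Let us say how the proof relates to earlier work. Approximating a component property by local events along a stationary walk is the idea of Lyons and Schramm. Running the walk on a graph of trifurcations, in the sense of \cite{BK,BLPS2}, is the idea of Mu and Sapozhnikov. We use no pivotal sets, and show instead that gluing components together does not change their type. The principle that a shared branch determines the type was formulated for Cayley graphs and random rooted networks by El Alami, Pete and Tim\'ar \cite[Section~2]{EPT}.

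Two further points account for the generality. First, we measure branches by their mass, and let each trifurcation choose only three neighbors. No transport then involves the number of local components, and \eqref{eq:MS} disappears. Second, we build the graph inside a slab on which $w$ is almost constant, and count only branches with infinite mass \emph{in that slab}. The walk is then stationary up to a bounded factor, and it is transient because the graph contains binary trees.

\smallskip

In Section~\ref{sec:notation} we state an abstract result, Theorem~\ref{thm:abstract}. Sections~\ref{sec:slabs}--\ref{sec:walk} treat slabs, trifurcations and the random walk. Theorems~\ref{thm:abstract}, \ref{thm:main} and \ref{thm:graph} are proved in Section~\ref{sec:proof}, Proposition~\ref{prop:volume} and Theorem~\ref{thm:mono} in Section~\ref{sec:volume}, and Theorem~\ref{thm:example} in Section~\ref{sec:example}.

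\section{Definitions and notation}\label{sec:notation}

Until the end of the proof of Theorem~\ref{thm:abstract}, $\X$ is any proper geodesic metric space with origin $0$, and $\Gamma$ is any closed group of isometries of $\X$. The action is proper, but need not be transitive. We write $\bar g=g0$ and denote the left Haar measure by $dg$ or $|\cdot|$. The homomorphism $w$ satisfies
\begin{equation}\label{eq:haar}
\int f(g^{-1})w(g)\,dg=\int f(g)\,dg,\qquad \int f(gh)\,dg=w(h)\int f(g)\,dg .
\end{equation}
We fix a compact neighborhood $B_0$ of the identity. Countably many of its translates cover $\Gamma$.

Fix a compactly supported probability measure $\nu$ on $\X$. To $A\subseteq\X$ we associate the measure
\[
\sigma_A(dg)=\nu(g^{-1}A)\,dg
\]
on $\Gamma$. The map $A\mapsto\sigma_A$ is countably additive and equivariant, $\sigma_\X=dg$, and $\sigma_A$ is finite for bounded $A$. We call $A$ \emph{heavy} if $\int w\,d\sigma_A=\infty$. In the setting of Theorem~\ref{thm:main} we take $\nu=\delta_0$. Then $\sigma_A(\Gamma)$ is a constant multiple of $\mu(A)$, and the two definitions of heaviness agree.

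A configuration $\omega$ is a locally finite point measure on $\X$, possibly with marks in a standard Borel space. An event is \emph{local} if it depends only on the restriction of $\omega$ to a bounded set. Let $\bP$ be a $\Gamma$-invariant law on configurations, and let $\cS=\cS(\omega)\subseteq\X$ satisfy $\cS(g\omega)=g\cS(\omega)$. Components are path components. We assume that $\cS$ and the connectivity relations used below are measurable, which is routine in our applications.

\begin{definition}\label{def:tame}
The set $\cS$ is \emph{tame} if almost surely every bounded subset of $\cS$ is covered by finitely many path-connected subsets of $\cS$ of diameter at most $1$.

An \emph{$n$-gluing} is a random pair $(\omega,\omega')$ such that $\omega$ has law $\bP$, the law of $\omega'$ is absolutely continuous with respect to $\bP$, and almost surely, with $\cS'=\cS(\omega')$,
\[
\omega'=\omega\text{ outside a bounded set},\qquad \cS\cup\B(0,n)\subseteq\cS',\qquad \cS'\setminus\cS\text{ is bounded}.
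\]
\end{definition}

\begin{theorem}\label{thm:abstract}
If $\cS$ is tame and an $n$-gluing exists for every $n$, then the heavy components of $\cS$ are indistinguishable.
\end{theorem}

We need the following standard form of the mass-transport principle, cf.\ \cite{BLPS1,BS}.

\begin{lemma}\label{l:mtp}
Let $M$ be a countable sum of finite measures on $\Gamma\times\Gamma$, and assume that $M$ is invariant under diagonal left multiplication. Then
\[
M(B_0\times\Gamma)=\int_{\Gamma\times B_0}\frac{w(g)}{w(h)}\,M(dg,dh).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:haar} and the invariance of $M$,
\begin{align*}
|B_0|\,M(B_0\times\Gamma)&=\iint\one_{B_0}(g)\one_{B_0}(\gamma h)\,w(h)^{-1}\,M(dg,dh)\,d\gamma\\
&=\iint\one_{B_0}(\gamma^{-1}g)\one_{B_0}(h)\,w(\gamma)w(h)^{-1}\,M(dg,dh)\,d\gamma .
\end{align*}
It remains to note that $\int\one_{B_0}(\gamma^{-1}g)w(\gamma)\,d\gamma=w(g)|B_0|$.
\end{proof}

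\begin{lemma}\label{l:far}
Let $\Gamma$ be non-compact and $(\omega,\omega')$ be a gluing. For every event $A$, the probability that $\one_A(g^{-1}\omega)\neq\one_A(g^{-1}\omega')$ tends to $0$ as $g\to\infty$. In particular, every invariant function almost surely takes the same value at $\omega$ and $\omega'$.
\end{lemma}
\begin{proof}
This is clear for local $A$. In general, choose a local $A'$ with $\bP[A\triangle A']$ small. By invariance and absolute continuity, $g(A\triangle A')$ has small probability under the laws of both $\omega$ and $\omega'$, uniformly in $g$.
\end{proof}

\section{Heavy components and slabs}\label{sec:slabs}

Fix $\ell>0$. Let $U$ be a uniformly random coset of $\ell\Z$ in $\R$, independent of $\omega$. The \emph{slabs} are the sets
\[
\{g\in\Gamma:\ t\leq\log w(g)<t+\ell\},\qquad t\in U.
\]
They form a $\Gamma$-invariant random partition of $\Gamma$, ordered by height. Within a slab, the ratio $w(g)/w(h)$ lies between $e^{-\ell}$ and $e^\ell$. If $\Gamma$ is unimodular, only one slab is non-empty and this section is not needed.

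Random slabs are used in a similar way in \cite{Hu}. The next lemma is a variant of Maharam's recurrence theorem \cite{Mah}; for related statements on graphs, see \cite{Timar} and \cite[Remark~4.11]{CTT}.

\begin{lemma}\label{l:slab}
Almost surely, $\sigma_C(H)\in\{0,\infty\}$ for every heavy component $C$ and every slab $H$.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$. Call $H$ \emph{thin} for a heavy component $C$ if $\varepsilon\leq\sigma_C(H)<\infty$. In that case, let $\pi_{C,H}$ be the normalized restriction of $\sigma_C$ to $H$. It suffices to show that there are no thin slabs.

First let $M=\bE\sum\sigma_C\otimes\pi_{C,H}$, where the sum is over the heavy components $C$ that have a highest thin slab $H$. Then $M(B_0\times\Gamma)\leq|B_0|$. As $\int w\,d\sigma_C=\infty$, Lemma~\ref{l:mtp} forces $\pi_{C,H}(B_0)=0$ for all these pairs, almost surely. By invariance, there are no such pairs.

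Hence every thin slab $H$ of $C$ has a next thin slab $H^+$ above it. Let $M=\bE\sum\pi_{C,H}\otimes\pi_{C,H^+}$, summing over all thin pairs $(C,H)$, and put $a=M(B_0\times\Gamma)$. Then $a\leq|B_0|/\varepsilon$. Also $M(\Gamma\times B_0)\leq a$, since $H\mapsto H^+$ is injective for each $C$. But $w(g)<w(h)$ for $M$-almost every $(g,h)$, so Lemma~\ref{l:mtp} gives $a=0$.
\end{proof}

\section{The graph of trifurcations}\label{sec:graph}

Fix $r>0$. Let $\cY$ be a Poisson process on $\Gamma$ with intensity $dg$ and independent uniform labels, independent of $\omega$ and $U$. Every bounded set contains only finitely many of the points $\bar y$, $y\in\cY$. For $A\subseteq\X$, we abbreviate $\bar y\in A$ to $y\in A$. The slab containing $y$ is denoted by $H(y)$.

Call $y\in\cY$ \emph{isolated} if $y\in\cS$ and $\dist(\bar y,\bar z)>2r$ for all other $z\in\cY$. For such $y$, let $C$ be its component in $\cS$ and $L(y)$ its component in $\cS\cap\B(\bar y,r)$. The \emph{branches} of $y$ are the components of $C\setminus L(y)$. A branch $D$ is \emph{large} if $\sigma_D(H(y))=\infty$.

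\begin{definition}
A \emph{trifurcation} is an isolated point with at least three large branches. The set of trifurcations is denoted by $T$. Two trifurcations are \emph{related} if they lie in the same slab and in the same component of $\cS$.
\end{definition}

If $y\neq z$ are isolated points in the same component $C$, then $L(y)$ and $L(z)$ are at positive distance. Hence $L(z)$ lies in a single branch of $y$, which we denote by $D_y(z)$. By continuity,
\begin{equation}\label{eq:path}
\begin{gathered}
\text{a path that meets $L(y)\cup L(z)$ has an initial segment}\\
\text{that ends in one of these two sets and misses the other.}
\end{gathered}
\end{equation}
Applying this to a path from an arbitrary point of $C$ to $\bar y$, we get $C=D_y(z)\cup D_z(y)$, that is,
\begin{equation}\label{eq:nest}
C\setminus D_z(y)\subseteq D_y(z).
\end{equation}

A trifurcation \emph{separates} two trifurcations related to it if they lie in different branches of it. Two distinct related trifurcations are \emph{adjacent} if no third one separates them.

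\begin{lemma}\label{l:branch}
Almost surely, every large branch of every trifurcation $y$ contains a trifurcation adjacent to $y$.
\end{lemma}
\begin{proof}
Call a large branch $D$ of $y\in T$ \emph{empty} if it contains no trifurcation related to $y$. By \eqref{eq:nest}, the empty branches of the trifurcations in one slab are pairwise disjoint. So the measure $M=\bE\sum\sigma_D|_{H(y)}\otimes\delta_y$, summed over all $y\in T$ and their empty branches $D$, satisfies $M(B_0\times\Gamma)\leq|B_0|$. An empty branch of a point $y\in B_0$ would contribute $\infty$ to the right-hand side of Lemma~\ref{l:mtp}. Thus there are no empty branches.

Now let $D$ be a large branch of $y$, and let $z\in D$ be related to $y$. If $v$ separates $y$ and $z$, then $L(v)$ meets any given path from $\bar y$ to $\bar z$ in $\cS$. So there are finitely many such $v$. Choose $z$ to minimize their number, and suppose that some $v$ separates $y$ and $z$. Then $z\in D_y(v)$ by \eqref{eq:nest}, so $v\in D$. If $u$ separates $y$ and $v$, then \eqref{eq:nest} gives $y\in D_v(u)$. Hence $z\notin D_v(u)$, so that $z\in D_u(v)$, and $u$ separates $y$ and $z$. Thus fewer trifurcations separate $y$ from $v$ than from $z$, a contradiction.
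\end{proof}

Each $y\in T$ lists its adjacent trifurcations by increasing distance from $\bar y$, breaking ties by labels. Going through the list, it \emph{chooses} a trifurcation whenever it has not yet made a choice in the same branch, and stops after three choices. Let $F$ be the unoriented graph on $T$ in which every vertex is joined to its three choices.

\begin{lemma}\label{l:F}
\begin{itemize}
\item[(a)] $\bE\sum_{y\in T\cap B_0}\deg_F(y)\leq3(1+e^\ell)|B_0|$. In particular, $F$ is almost surely locally finite.
\item[(b)] Almost surely, for all distinct related $z,v\in T$, the graph $F$ contains an infinite binary tree rooted at $v$ with all vertices in $D_z(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), apply Lemma~\ref{l:mtp} to $\bE\sum\delta_y\otimes\delta_z$, summed over the pairs such that $y$ chooses $z$. For (b), regard $z$ as the parent of $v$. Take as children of $v$ two of its choices $c_1,c_2$ outside $D_v(z)$, and iterate. By \eqref{eq:nest}, $C\setminus D_{c_i}(v)\subseteq D_v(c_i)$. So the sets $C\setminus D_{c_i}(v)$, $i=1,2$, are disjoint subsets of $C\setminus D_v(z)$ that do not contain $v$. By induction, all descendants are distinct and lie in $C\setminus D_v(z)\subseteq D_z(v)$.
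\end{proof}

\section{Reading the type along a random walk}\label{sec:walk}

Given $F$, let $P_v$ be the law of the simple random walk $(W_t)_{t\geq0}$ on $F$ started at $v$, and let $p_t$ be its transition probabilities.

\begin{proposition}\label{prop:walk}
Let $\cA$ be an invariant component property. There are deterministic times $t_k$, radii $R_k$, and events $A_k$ depending only on $\omega|_{\B(0,R_k)}$, with the following property. Almost surely, for every $v\in T$ and $P_v$-almost every $W$, for all large $k$,
\begin{equation}\label{eq:read}
\dist(\bar W_{t_k},\bar v)>R_k+k\qquad\text{and}\qquad\one_{A_k}(W_{t_k}^{-1}\omega)=\one_\cA(\bar v,\omega).
\end{equation}
\end{proposition}
\begin{proof}
Let $A=\{\omega:(0,\omega)\in\cA\}$, and choose local events $A_k$ with $\sum_k\bP[A\triangle A_k]<\infty$. Call $y\in\cY$ \emph{$k$-bad} if $y^{-1}\omega\in A\triangle A_k$. Since $\cY$ is independent of $\omega$, almost surely each $y$ is $k$-bad for only finitely many $k$. By Lemma~\ref{l:F}(a) and dominated convergence, we may pass to a subsequence such that
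\[
\bE\sum_{u\in T\cap B_0}\deg_F(u)\one_{\{u\text{ is $k$-bad}\}}\leq2^{-k}.
\]
Choose $R_k$ such that $A_k$ depends only on $\omega|_{\B(0,R_k)}$. The components of $F$ are infinite, so $p_t(v,u)\to0$ as $t\to\infty$ for all $u,v$. Hence there is $t_k$ with
\[
\bE\sum_{v\in T\cap B_0}P_v\big[\dist(\bar W_{t_k},\bar v)\leq R_k+k\big]\leq2^{-k}.
\]
Now apply Lemma~\ref{l:mtp} to
\[
M=\bE\sum_{u,v\in T}\deg_F(u)\,p_{t_k}(u,v)\one_{\{u\text{ is $k$-bad}\}}\,\delta_u\otimes\delta_v .
\]
The walk is reversible and stays in one slab, so we obtain
\[
\bE\sum_{v\in T\cap B_0}\deg_F(v)\,P_v[W_{t_k}\text{ is $k$-bad}]\leq e^\ell2^{-k}.
\]
Since $\bar W_t$ stays in the component of $\bar v$, we have $\one_A(W_t^{-1}\omega)=\one_\cA(\bar v,\omega)$ for all $t$. The Borel--Cantelli lemma now gives \eqref{eq:read} for $v\in B_0$, and invariance gives it for all $v$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:abstract}, \ref{thm:main} and \ref{thm:graph}}\label{sec:proof}

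\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Suppose that heavy components of both types $\cA$ and $\neg\cA$ coexist with positive probability. In particular, $\Gamma$ is non-compact.

\smallskip
\emph{Step 1: two heavy components.} Suppose that, with positive probability, there are exactly two heavy components and their types differ. Heavy sets have positive mass for the Radon measure $A\mapsto\sigma_A(\Gamma)$. By Fubini's theorem, there are $a,b\in\X$ such that the event
\[
G=\{\text{there are exactly two heavy components, they contain $a$ and $b$, and their types differ}\}
\]
has probability $\delta>0$; here $a$ and $b$ lie in different components. Choose $n$ so that the probability of having exactly two heavy components, not both meeting $\B(0,n)$, is less than $\delta/2$. Take an $n$-gluing. By Lemma~\ref{l:far}, for a suitable $g$, both $g^{-1}\omega$ and $g^{-1}\omega'$ lie in $G$ with probability more than $\delta/2$. So with positive probability, $ga$ and $gb$ are connected in $\cS'$ but have different types in $\omega'$. This is absurd.

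\smallskip
\emph{Step 2: making a trifurcation.} By Step 1, with positive probability there are three distinct heavy components $C_1,C_2,C_3$, not all of the same type. Let $K=\{g:\bar g\in\B(0,n)\}$. We choose $n\geq1$ so that, still with positive probability, each $C_i$ meets $\B(0,n)$ and has $\sigma_{C_i}(K)>0$.

Take an $n$-gluing, and let $C'$ be the component of $\cS'$ that contains $\B(0,n)$. By absolute continuity, $\cS'$ is tame. Hence $\B(0,n)\cup(C'\setminus\cS)$ lies in a bounded path-connected subset of $C'$. Choose $r$ so that, still with positive probability, this subset has diameter at most $r$. Choose $\ell>2\max_K|\log w|$.

We use the same $\cY$ and $U$, independent of $(\omega,\omega')$, for both configurations. Objects built from $\omega'$ carry a prime. The almost sure statements of Sections~\ref{sec:slabs}--\ref{sec:walk} hold for both $\omega$ and $\omega'$. With positive probability, in addition to the above, $K$ lies in a single slab $H$ and contains a point $y\in\cY$ with $\dist(\bar y,\bar z)>2r$ for all other $z\in\cY$. We work on this event. Then
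\begin{equation}\label{eq:inside}
C'\setminus\cS\subseteq L'(y),
\end{equation}
so each branch of $y$ in $\cS'$ lies in a single component of $\cS$.

A branch of $y$ that is not contained in $\B(\bar y,r+2)$ meets the sphere of radius $r+2$ around $\bar y$. By tameness, there are only finitely many such branches. By Lemma~\ref{l:slab}, $\sigma_{C_i}(H)=\infty$. Since $C_i\subseteq C'$, it follows that $y$ has a large branch $D_i\subseteq C_i$ in $\cS'$, for each $i$. In particular, $y\in T'$.

We will show that the type of $C_i$ in $\omega$ equals the type of $C'$ in $\omega'$. As this holds for $i=1,2,3$, it gives the desired contradiction. Fix $i$. From now on, all points of $\cY$ considered lie in $H$.

\smallskip
\emph{Step 3: the graphs $F$ and $F'$ agree deep inside $D_i$.} By Lemma~\ref{l:branch}, there is $z\in T'$ in $D_i$. Let $D$ and $\widetilde D$ be two large branches of $z$ in $\cS'$ that do not contain $y$. By \eqref{eq:nest}, the sets $L'(z)$, $D$ and $\widetilde D$ lie in $D_i\subseteq\cS$. Hence $L(z)=L'(z)$, and $D,\widetilde D$ are also branches of $z$ in $\cS$.

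Let $v\in D$ be isolated. Then $L'(v)\subseteq D$, so $L(v)=L'(v)$. We claim that
\begin{equation}\label{eq:same}
\begin{gathered}
\text{two points of $D\cup L(z)$ are joined by a path in $\cS'\setminus L(v)$}\\
\text{if and only if they are joined by a path in $\cS\setminus L(v)$.}
\end{gathered}
\end{equation}
Take such a path in $\cS'\setminus L(v)$. If it misses $L'(y)$, it lies in $\cS$ by \eqref{eq:inside}. Otherwise apply \eqref{eq:path} from each end. Neither endpoint lies in $D'_z(y)$, so we get two segments that end in $L(z)$ and miss $L'(y)$. Joining them inside $L(z)$ proves \eqref{eq:same}.

In either configuration, the branches of $v$ that do not contain $z$ lie in $D$, by \eqref{eq:nest}. So they are the same in both, by \eqref{eq:same}. The branch containing $z$ contains $\widetilde D$, and is therefore large in both. Thus $v\in T$ if and only if $v\in T'$.

Using Lemma~\ref{l:branch} again, pick a trifurcation $z_*\in D$ and a large branch $D_*$ of $z_*$ that does not contain $z$. It is a branch in both configurations, and $D_*\subseteq D$. Let $T_*$ be the set of trifurcations in $D_*$. It is non-empty and the same in both configurations.

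In either configuration, $z_*$ separates the points of $T_*$ from all other related trifurcations. So every trifurcation adjacent to a point of $T_*$ lies in $T_*\cup\{z_*\}$. By \eqref{eq:nest}, a trifurcation that separates two points of $T_*\cup\{z_*\}$ must itself lie in $T_*$. Together with \eqref{eq:same}, this shows that each $v\in T_*$ has the same adjacent trifurcations in both configurations, divided into branches in the same way. It therefore makes the same three choices. Consequently, $F$ and $F'$ induce the same graph $F_*$ on $T_*$, and all their edges leaving $T_*$ end at $z_*$.

\smallskip
\emph{Step 4: comparing the walks.} Let $N$ be the finite set of neighbors of $z_*$ in $F$ or $F'$. By Lemma~\ref{l:F}(b), $F_*$ contains an infinite binary tree, so it has a transient component. Hence there is $v\in T_*$ from which simple random walk on $F_*$ avoids $N$ forever with positive probability. On the trajectories in $T_*\setminus N$, the laws of the walks on $F_*$, $F$ and $F'$ coincide. So there is a trajectory $W$ for which \eqref{eq:read} holds for both $\omega$ and $\omega'$, for all large $k$.

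The configurations differ only in a bounded set. By the first part of \eqref{eq:read}, they agree on $\B(\bar W_{t_k},R_k)$ for large $k$. By the second part, $\one_\cA(\bar v,\omega)=\one_\cA(\bar v,\omega')$. Since $v\in C_i\subseteq C'$, this is the required equality of types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cV$ is open and $\cO$ is a locally finite union of closed balls. So their connected components are path components, and have positive volume.

A homogeneous Riemannian manifold is complete and real analytic. Each ball is the image of a Euclidean ball under the exponential map, and so is subanalytic. Finite Boolean combinations of subanalytic sets are subanalytic, and a bounded subanalytic set has finitely many components, each path-connected \cite{BM}. Applying this to $\cS\cap\B(x,\frac12)$ shows that $\cS$ is tame.

For $\cS=\cV$, we obtain an $n$-gluing by deleting all points in $\B(0,n+1)$. For $\cS=\cO$, we cover $\B(0,n)$ by finitely many balls of radius $\frac12$ and insert an independent uniform point in each. Part (a) now follows from Theorem~\ref{thm:abstract}. Heavy components are unbounded, so the ``if'' part of (b) follows too.

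\smallskip

For the converse, suppose that the unbounded components are indistinguishable, and that the event $E$ that some unbounded component is light has positive probability. For a light component $C$, let $\pi_C$ be the normalization of $w\,d\mu|_C$, and put
\[
\varphi(C,\omega)=\int\pi_C(dx)\int_\cS e^{-\dist(x,x')^2}\mu(dx').
\]
This quantity is invariant, and it is finite because volume grows at most exponentially. Let $\Phi(\omega)$ be its supremum over the unbounded light components, with $\sup\emptyset=0$. Apply indistinguishability to the properties ``$C$ is light and $\varphi(C,\omega)>q$'', for rational $q$. It follows that almost surely $\varphi(C,\omega)=\Phi(\omega)$ for all unbounded light $C$.

Almost surely on $E$ there are infinitely many such components. Otherwise, averaging their measures $\pi_C$ and taking expectations would give a non-zero finite invariant measure on $\X$. In particular, on $E$ the set $\X\setminus\cS$ is non-empty, and so has positive volume.

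Choose $n$ such that $E\cap\{\mu(\B(0,n)\setminus\cS)>0\}$ has positive probability, and take an $n$-gluing. By tameness, only finitely many components of $\cS$ come within distance $1$ of $\cS'\setminus\cS$. So on this event some unbounded light component $C$ of $\cS$ is also a component of $\cS'$, and
\[
\Phi(\omega')\geq\varphi(C,\omega')>\varphi(C,\omega)=\Phi(\omega).
\]
This contradicts Lemma~\ref{l:far}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $\X$ be the metric graph with edges of length $1$, and let $\nu$ be uniform on $O$. If $x=g_0o$ with $o\in O$, then the right Haar measure of $\{g:go=x\}$ is $w(g_0)|\Gamma_o|=|\Gamma_x|$. So the two definitions of heaviness agree. Encode the percolation by the midpoints of the open edges, or by the open vertices, and let $\cS$ be the open subgraph. It is tame by local finiteness. Opening everything in $\B(0,n+1)$ is an $n$-gluing. Theorem~\ref{thm:abstract} applies.
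\end{proof}

\section{Proofs of Proposition~\ref{prop:volume} and Theorem~\ref{thm:mono}}\label{sec:volume}

We use the following theorem of Basu \cite[Theorem~2.2]{Basu}. Let $Z\subseteq\R^k\times\R^l$ be closed and definable in an o-minimal structure, for instance compact and subanalytic. Then any $n\geq1$ fibers $\{t:(t,v)\in Z\}$ cut $\R^k$ into at most $C(Z)n^k$ cells. Here a cell is a connected component of an intersection of some of these fibers with the complements of the others.

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
An unbounded occupied component contains infinitely many disjoint unit balls. We turn to $\cV$. Let $N$ be the number of its unbounded components that meet $\B(0,1)$, and let $n=\omega(\B(0,2))$.

(a) Let $C^+=\{x:\B(x,1)\cap C\neq\emptyset\}$. Put $M=\bE\sum\sigma_{C^+}\otimes\sigma_C/\sigma_C(\Gamma)$, summed over the unbounded components of finite volume. Then $M(B_0\times\Gamma)\leq|B_0|\,\bE N<\infty$. But $C^+$ has infinite volume when $C$ is unbounded. By Lemma~\ref{l:mtp} with $w=1$, the sum is almost surely empty.

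In the remaining cases we show that $\bE N<\infty$. Note that each component counted by $N$ meets the sphere $\Sigma$ of radius $1$ around $0$.

(b) Spherical coordinates followed by $\exp_0$ give an analytic map $\psi:[0,1]^{d-1}\to\B(0,1)$ whose image contains $\Sigma$. The sets $\psi^{-1}(\B(x,1))$, $x\in\B(0,2)$, include the cube itself. They are the fibers of the compact subanalytic set
\[
\{(t,v)\in[0,1]^{d-1}\times\R^d:\ |v|\leq2,\ \dist(\psi(t),\exp_0v)\leq1\}.
\]
So $\psi^{-1}(\cV)$ has at most $C(n+1)^{d-1}$ components, and this bounds $N$.

(c) For $\Hy^d$ use the Poincar\'e ball model, centered at $0$. Then all balls are Euclidean balls, and the trace of each on $\Sigma$ is the trace of a closed half-space. We may assume that $\cV\cap\Sigma\neq\emptyset$. Then $\cV\cap\Sigma=P^\circ\cap\Sigma$ for a convex polytope $P$ with at most $n+2d$ facets. Fix $c\in P^\circ$ strictly inside $\Sigma$.

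Given $x\in P^\circ\cap\Sigma$, let $v$ be a vertex of $P$ that maximizes $\langle\cdot,x\rangle$. The segment $(x,v]$ lies in $P$ and strictly outside $\Sigma$. Its radial projection from $c$ onto $\Sigma$ therefore lies in $P^\circ$, and joins $x$ to the projection of $v$. So $N$ is at most the number of vertices of $P$. By the upper bound theorem \cite{McM}, this is at most $C(n+1)^{\lfloor d/2\rfloor}$.

(d) Take $k\geq2$ of the components counted by $N$, and in each a simple arc crossing the annulus with radii $1$ and $7$. These arcs divide the annulus into $k$ sectors. In each sector, some arc of the circle of radius $4$ joins the two sides. It cannot be vacant, so it meets one of the unit balls. That ball stays in the annulus and misses the vacant arcs, so it lies in the sector. Thus $\B(0,7)$ contains $k$ disjoint unit balls, and $N$ is bounded by a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
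We follow the deduction in \cite{LS,MS}. Let $\omega$ consist of two independent Poisson processes with intensities $\lambda_1$ and $\lambda_2-\lambda_1$, told apart by marks. Let $\cV_1$ be the vacant set of the first, and $\cV_2\subseteq\cV_1$ that of their union. Theorem~\ref{thm:abstract} applies to $\cS=\cV_1$. Containing a heavy component of $\cV_2$ is an invariant component property. Exactly one component of $\cV_1$ has it, and that component is heavy. Hence there is no other heavy component. The last assertion follows from Proposition~\ref{prop:volume}(b).
\end{proof}

\section{Proof of Theorem~\ref{thm:example}}\label{sec:example}

We first build thin unbounded tubes out of balls of varying radii. We then pass to unit balls by adding a dimension, and finally perturb the process to make it tolerant.

Call a random family of closed balls in a Euclidean space \emph{good} if it is translation invariant, locally finite, has uniformly bounded radii, and the complement of its union almost surely has an unbounded component of finite volume. It has \emph{moment $p$} if the number of its balls meeting a unit ball has a finite $p$-th moment.

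\begin{lemma}\label{l:tubes}
For every integer $m\geq0$ there is a good family in $\R^2\times\R^{2m}$. For $m\geq1$ it has moment $p$ for all $p<m/8$.
\end{lemma}
\begin{proof}
We start from the classical H-tree. Let $s,t$ be independent Haar distributed $2$-adic integers, let $\operatorname{val}$ be the $2$-adic valuation, and put
\[
V_k=\{(x,y)\in\Z^2:\ \operatorname{val}(x+s)=\lceil k/2\rceil,\ \operatorname{val}(y+t)=\lfloor k/2\rfloor\},\qquad k\geq0.
\]
Join each point of $V_{k-1}$ to the nearest point of $V_k$ in the horizontal direction if $k$ is odd, and in the vertical direction if $k$ is even. These are the \emph{segments of level $k$}; their length is $2^{\lceil k/2\rceil-1}\leq2^{k/2}$. Comparing valuations shows that segments meet only at common endpoints. Each point of $V_k$, $k\geq1$, is a T-junction, with two opposite incoming segments of level $k$ and a perpendicular outgoing segment of level $k+1$.

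Every point of $V_0$ starts an infinite path with one segment of each level, and $2^k$ such paths pass through each point of $V_k$. For a closed unit lattice square $Q$, let $k_Q$ be the largest level of a segment within distance $1$ of $Q$. The law of the tree is $\Z^2$-invariant and $V_k$ has density $2^{-k-2}$, so
\begin{equation}\label{eq:kQ}
\bP[k_Q=k]\leq C2^{-k/2}.
\end{equation}

We will turn the paths into disjoint rays $R$ in $\R^2\times\R^{2m}$, with union $\Lambda$. Write $R^k$ for the part of $R$ that follows its segment of level $k$. For a decreasing sequence $\varepsilon_k\leq\frac14$, put
\[
O_R=\bigcup_{k\geq1}\{x:\dist(x,R^k)<\varepsilon_k\}.
\]
We will arrange, by a $\Z^2$-equivariant rule, that
\begin{itemize}
\item[(i)] the open sets $O_R$ are pairwise disjoint and have finite volume;
\item[(ii)] for each $Q$, finitely many balls of bounded radii, all missing $\Lambda$, cover the part of $Q\times[-2,2]^{2m}$ outside $\bigcup_RO_R$.
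\end{itemize}
The rays will lie in $\R^2\times[-1,1]^{2m}$. So these balls cover $\partial O_R$ and miss $R$, and $R$ lies in an unbounded component of finite volume of their complement. Repeating the picture with a large period in the last $2m$ coordinates, and applying a uniform random shift, gives a good family.

\smallskip
\emph{The case $m=0$.} Replace each segment of level $k$ by $2^{k-1}$ equally spaced parallel lanes within distance $\frac14$ of it. At each junction, connect the lanes of the two incoming segments to the two halves of the outgoing lanes, in planar order and by a fixed rule. This gives disjoint polygonal rays. The distance from $R^k$ to all other rays is bounded below in terms of $k$, so (i) holds if $\varepsilon_k$ decreases fast enough. For (ii), cover $Q$ by balls of radius $\varepsilon_{k_Q}/3$ centered on a fine grid in $Q$, and keep those that miss $\Lambda$.

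\smallskip
\emph{The case $m\geq1$.} Write points as $(u,z)$, with \emph{base point} $u\in\R^2$ and $z\in\mathbb C^m=\R^{2m}$. At each junction, label the left or lower incoming segment by $0$ and the other by $1$. Consider a path whose segments have labels $b_1,b_2,\dots$. For $1\leq j\leq m$, define $\theta_j$ at its vertex in $V_k$ by
\[
\theta_j=\sum_{i\leq k,\ i\equiv j\ (\mathrm{mod}\ m)}b_i\,2^{-\lceil i/m\rceil},
\]
and interpolate linearly along the segments. The ray of this path consists of the points $(u,e^{\mathrm i\theta_1(u)},\dots,e^{\mathrm i\theta_m(u)})$, with $u$ on the path. Let $\Lambda_j$ be the projection of $\Lambda$ to the coordinates $(u,z_j)$. We record three facts.
\begin{itemize}
\item[(1)] If $(u,z_j)\in\Lambda_j$ for all $j$, then $(u,z)\in\Lambda$. Indeed, let $u$ lie on a segment of level $k$, with its endpoint in $V_k$ removed. The paths through $u$ correspond to all strings $(b_1,\dots,b_{k-1})$, and different $\theta_j$ depend on disjoint sets of labels.
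\item[(2)] Over a point of a segment of level $k$, distinct rays are at distance at least $2^{-k/m}/4$. Indeed, some $\theta_j$ differs by at least $2^{-\lceil k/m\rceil}$.
\item[(3)] Suppose that finitely many points of $\Lambda$ have base points at mutual distances at most $\eta<\frac13$. Then each can be moved by at most $2\eta$ along its ray so that all have the same base point. Indeed, the base points lie on a single unit lattice edge, or else within distance $\eta$ of a common endpoint of the unit edges carrying them.
\end{itemize}

Take $\varepsilon_k=2^{-k/m}/40$. Suppose that $R\neq\widetilde R$, $k\leq k'$ and $\dist(R^k,\widetilde R^{k'})<2\varepsilon_k$. By (3), the two rays come closer than $10\varepsilon_k$ over a common point of a segment of level $k$, contrary to (2). So the sets $O_R$ are disjoint. Their volume is at most $C\sum_k2^{k/2}\varepsilon_k^{2m+1}<\infty$. This proves (i).

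For (ii), let $\delta=c\,\varepsilon_{k_Q}$ with a small constant $c=c(m)$, and let $\rho_j=\min\{1,\dist(\cdot,\Lambda_j)\}$. For each $j$ and each point $(a,\zeta)$ of a $\delta$-net of $Q\times[-2,2]^2$, consider the set
\[
\big\{(u,z):\ |u-a|^2+m|z_j-\zeta|^2+|z|^2-m|z_j|^2\leq\rho_j(a,\zeta)^2-\delta^2\big\}.
\]
The quadratic part of the left-hand side is $|u|^2+|z|^2$. So this set is a ball within distance $C(m)$ of $(a,0)$, unless it is empty or a point, in which case we discard it. On $\Lambda$ we have $|z|^2=m|z_j|^2$, so the left-hand side is at least $\rho_j(a,\zeta)^2$ there. Hence the ball misses $\Lambda$.

Suppose that $(u,z)\in Q\times[-2,2]^{2m}$ is not covered. Choose net points $(a_j,\zeta_j)$ within distance $\delta$ of $(u,z_j)$. Then
\[
m\delta^2+|z|^2-m|z_j|^2\geq\rho_j(a_j,\zeta_j)^2-\delta^2,\qquad 1\leq j\leq m.
\]
Summing over $j$ cancels the terms in $z$ and gives $\sum_j\rho_j(a_j,\zeta_j)^2\leq m(m+1)\delta^2$. So $(u,z_j)$ is within distance $(m+2)\delta$ of $\Lambda_j$ for every $j$. By (3) and (1), $(u,z)$ is within distance $C(m)\delta$ of a point of $\Lambda$. For small $c$, this point lies over a segment of level at most $k_Q$, and $(u,z)\in\bigcup_RO_R$. This proves (ii).

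We used at most $C\delta^{-4}\leq C'2^{4k_Q/m}$ balls for $Q$. By \eqref{eq:kQ}, this number has a finite $p$-th moment when $4p/m<1/2$.
\end{proof}

\begin{lemma}\label{l:lift}
Suppose that there is a good family in $\R^{d-1}$. Then $\X=\R^d$ and $\X=\Hy^d$ carry an isometry invariant point measure $\omega_0$ whose vacant set almost surely has infinitely many unbounded components of finite volume at mutual distances at least $8$. If the family has moment $p$, then $\bE[\omega_0(\B(0,2))^p]<\infty$.
\end{lemma}
\begin{proof}
Write $\X$ as $\R^{d-1}\times\R$, or as the upper half-space, and let $Z=\R^{d-1}\times\{1\}$. Rescale the good family so that all radii are small.

For each of its balls $B$, of radius $s$, there are two unit balls of $\X$ with trace $B\times\{1\}$ on $Z$. In $\R^d$, their centers have heights $1\pm\sqrt{1-s^2}$. In $\Hy^d$, their centers have heights $h=\cosh1\pm\sqrt{\sinh^21-s^2}$, and they are Euclidean balls centered at heights $h\cosh1$. In both cases, for small $s$, one Euclidean center lies above height $\frac54$ and the other below height $\frac34$. So the two balls together cover $B\times[\frac34,\frac54]$.

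Take all these unit balls. Add a randomly shifted periodic family of unit balls that miss $Z$ and cover $\R^{d-1}\times\{\frac34,\frac54\}$. Let $C$ be an unbounded component of finite volume for the good family. Then $C\times\{1\}$ is vacant, and its vacant component lies in $C\times(\frac34,\frac54)$. That component is unbounded and has finite volume. Apply a uniformly random orthogonal map of $\R^{d-1}$ and, in the Euclidean case, reflect in $Z$ with probability $\frac12$. The law of the picture is now invariant under all isometries of $\X$ that preserve $Z$. All centers are within distance $2$ of $Z$.

There is an isometry invariant random family of infinitely many copies of $Z$ at mutual distances at least $10$. In $\R^d$, take equally spaced parallel hyperplanes with a random direction and offset. In $\Hy^d$, take a non-uniform lattice $\Gamma_0$ and the lifts of a deep horospherical cusp section of $\Gamma_0\backslash\Hy^d$. Move them by a random isometry distributed according to the invariant probability measure on $\operatorname{Isom}(\Hy^d)/\Gamma_0$.

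Place an independent copy of our picture along each copy of $Z$, and let $\omega_0$ be the set of centers. The centers in $\B(0,2)$ come from a bounded part of a single copy, which gives the moment bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
In the Euclidean case, the unit balls produced by Lemma~\ref{l:lift} again form a good family. So Lemma~\ref{l:tubes} and repeated use of Lemma~\ref{l:lift} give $\omega_0$ with the required components and moments whenever $d\geq2m+3$, $m\geq0$. It remains to achieve tolerance.

For each unbounded component $C$ of finite volume of $\cV(\omega_0)$, let
\[
h_C(x)=\frac1{\mu(C)}\int_Ce^{-\dist(x,x')^2}\mu(dx').
\]
For a small constant $c\in(0,1)$, put $h(x)=c\min\big(\{1\}\cup\{h_C(x):\dist(x,C)\leq2\}\big)$. By tameness the minimum is over a finite set, so $h>0$. Given $\omega_0$, delete each of its points $x$ independently with probability $h(x)/\omega_0(\B(x,1))$, and add an independent Poisson process of intensity $h\,d\mu$. Call the result $\omega$.

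The law of $\omega$ is isometry invariant and has the required moments. Given $\omega_0$, the restrictions of $\omega$ to a bounded set and to its complement are independent, and the first is empty with positive probability. So $\omega$ is deletion-tolerant. It is insertion-tolerant because the Poisson intensity is everywhere positive.

The measure $\sum_{x\in\operatorname{supp}\omega_0}\delta_x/\omega_0(\B(x,1))$ gives mass at most $1$ to every set of diameter at most $1$. Since volume grows at most exponentially, the integrals of $h_C$ against this measure and against $\mu$ are bounded by a constant depending only on $\X$. So for small $c$, given $\omega_0$, the expected number of points deleted or added within distance $2$ of $C$ is at most $\frac12$. If there are none, then $C$ is a component of $\cV(\omega)$.

For components at mutual distances at least $8$, these events are conditionally independent. Hence infinitely many of them occur almost surely. By Theorem~\ref{thm:main}(b), the unbounded vacant components are not indistinguishable.
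\end{proof}

\section{Boolean models with random radii}\label{sec:radii}

Now let the points carry i.i.d.\ positive radii. As in \cite[Section~13]{MS}, an inserted point receives an independent radius with the same law. For both $\cO$ and $\cV$, we assume that
\begin{equation}\label{eq:lf}
\text{almost surely only finitely many balls meet $\B(0,1)$.}
\end{equation}
This condition is imposed in \cite{MS} for the vacant set.

\begin{theorem}\label{thm:radii}
Assume that $\bP$ is $\Gamma$-invariant and satisfies \eqref{eq:lf}.
\begin{itemize}
\item[(a)] Theorem~\ref{thm:main} holds.
\item[(b)] If $\Gamma$ is unimodular, then almost surely all unbounded occupied components have infinite volume.
\item[(c)] Let $\X$ be a symmetric space and $\Gamma$ its isometry group. If the number of balls meeting $\B(0,1)$ has a finite $(d-1)$-th moment, then almost surely all unbounded vacant components have infinite volume.
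\end{itemize}
In particular, on every symmetric space, Theorem~\ref{thm:mono} holds for the unbounded vacant components of Poisson-Boolean models that satisfy \eqref{eq:lf}.
\end{theorem}
\begin{proof}
Fix $\rho>0$ such that a radius exceeds $\rho$ with probability $q>0$.

(a) We treat the radii as marks. Tameness follows from \eqref{eq:lf} as before. To glue in $\cO$, insert points in balls of radius $\rho/2$ covering $\B(0,n)$, with radii conditioned to exceed $\rho$. To glue in $\cV$, delete all points in $\B(0,N)$, where $N$ is the least integer for which this uncovers $\B(0,n)$. Since $N$ takes countably many values, the resulting law is absolutely continuous. The rest of the proof is unchanged.

(b) The proof of Proposition~\ref{prop:volume}(a) applies to $\cO$, so it suffices to bound the expected number of components meeting $\B(0,1)$. Those that meet it in a ball of radius more than $\rho$ are bounded in number, by comparing volumes. The others contain a center in $\B(0,1+\rho)$. Split this ball into finitely many cells of diameter at most $\rho$. The $k$ centers in a cell lie in one component unless all their radii are at most $\rho$. So each cell contributes at most $1+\sup_kk(1-q)^k$ in expectation.

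(c) The space $\X$ is a product of a Euclidean space, a compact space, and irreducible spaces of non-compact type. Up to scaling, each of the last is a totally geodesic submanifold $\exp\mathfrak p$ of a space of positive definite matrices, where $\mathfrak p$ is a linear space of symmetric matrices \cite[Section~2.6]{Eb}. There, the squared distance between $P$ and $Q$ is the sum of the squared logarithms of the eigenvalues of $P^{-1}Q$. On the compact factor the distance is subanalytic. So the distance of $\X$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. The sets $\psi^{-1}(\B(x,s))$, $x\in\X$, $s\geq0$, are therefore the fibers of one closed definable set, and the proof of Proposition~\ref{prop:volume}(b) applies.

Finally, in a Poisson-Boolean model satisfying \eqref{eq:lf}, the number of balls meeting $\B(0,1)$ is a Poisson variable with finite mean. So (c) applies, and the proof of Theorem~\ref{thm:mono} is unchanged.
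\end{proof}

\begin{thebibliography}{99}

\bibitem{Basu} S. Basu, Combinatorial complexity in o-minimal geometry, \emph{Proc. London Math. Soc.} 100 (2010), 405--428.

\bibitem{BLPS1} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Group-invariant percolation on graphs, \emph{Geom. Funct. Anal.} 9 (1999), 29--66.

\bibitem{BLPS2} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Critical percolation on any nonamenable group has no infinite clusters, \emph{Ann. Probab.} 27 (1999), 1347--1356.

\bibitem{BS} I. Benjamini and O. Schramm, Percolation in the hyperbolic plane, \emph{J. Amer. Math. Soc.} 14 (2001), 487--507.

\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{BK} R. Burton and M. Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989), 501--505.

\bibitem{CTT} R. Chen, G. Terlov and A. Tserunyan, Nonamenable subforests of multi-ended quasi-pmp graphs, arXiv:2211.07908.

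\bibitem{DM} L. van den Dries and C. Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994), 19--56.

\bibitem{Eb} P. Eberlein, \emph{Geometry of Nonpositively Curved Manifolds}, University of Chicago Press, 1996.

\bibitem{EPT} D. El Alami, G. Pete and \'A. Tim\'ar, Indistinguishability for recurrent clusters, arXiv:2512.18435.

\bibitem{HS} A. Holroyd and T. Soo, Insertion and deletion tolerance of point processes, \emph{Electron. J. Probab.} 18 (2013), no.~74.

\bibitem{Hu} T. Hutchcroft, Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs, \emph{J. Amer. Math. Soc.} 33 (2020), 1101--1165.

\bibitem{HP} T. Hutchcroft and M. Pan, Percolation at the uniqueness threshold via subgroup relativization, arXiv:2409.12283.

\bibitem{LS} R. Lyons and O. Schramm, Indistinguishability of percolation clusters, \emph{Ann. Probab.} 27 (1999), 1809--1836.

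\bibitem{Mah} D. Maharam, Incompressible transformations, \emph{Fund. Math.} 56 (1964), 35--50.

\bibitem{McM} P. McMullen, The maximum numbers of faces of a convex polytope, \emph{Mathematika} 17 (1970), 179--184.

\bibitem{MR} R. Meester and R. Roy, \emph{Continuum Percolation}, Cambridge University Press, 1996.

\bibitem{MS} Y. Mu and A. Sapozhnikov, Indistinguishability of unbounded components in the occupied and vacant sets of Boolean models on symmetric spaces, arXiv:2504.05027.

\bibitem{Tang} P. Tang, Heavy Bernoulli-percolation clusters are indistinguishable, \emph{Ann. Probab.} 47 (2019), 4077--4115.

\bibitem{Timar} \'A. Tim\'ar, Percolation on nonunimodular transitive graphs, \emph{Ann. Probab.} 34 (2006), 2344--2364.

\bibitem{Ty} J. Tykesson, The number of unbounded components in the Poisson Boolean model in hyperbolic space, arXiv:math/0610202.

\end{thebibliography}

\end{document}
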